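\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}
\def\cP{\mathcal{P}}\def\cM{\mathcal{M}}\def\cJ{\mathcal{J}}\def\cL{\mathcal{L}}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\d{\delta}\def\e{\varepsilon}
\def\k{\kappa}\def\l{\lambda}\def\si{\sigma}\def\th{\theta}\def\o{\omega}
\def\Th{\Theta}\def\O{\Omega}\def\pa{\partial}\def\we{\wedge}\def\f{\varphi}
\def\tr{\operatorname{tr}}\def\dist{\operatorname{dist}}
\def\qv{\langle B\rangle}

\begin{document}

\title{\bf Comparison of semicontinuous viscosity solutions of path-dependent PDEs, and the sharp modulus for Isaacs equations}
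\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove comparison for fully nonlinear degenerate parabolic path-dependent PDEs under the classical structure condition, for semisolutions which are merely semicontinuous in the uniform norm. For uniformly elliptic Isaacs equations we find the exact regularity required of the diffusion coefficients: comparison holds for all such equations with modulus of continuity $\rho$ in the path if and only if $\liminf_{r\to0}\rho(r)/\sqrt r=0$. In particular it fails at the H\"older exponent $1/2$. Below this exponent, even a linear equation may have two uniformly continuous solutions with the same terminal value, and the associated SDE may have two weak solutions.
\end{abstract}

\section{Introduction}

We study the comparison principle for the equation
\begin{equation}\label{PPDE}
-\pa_tu-G\big(t,\o,u,\pa_\o u,\pa^2_{\o\o}u\big)=0\quad\mbox{on }[0,T)\times\O,
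\end{equation}
where $\O$ is the space of continuous $\R^d$-valued paths issued from the origin, and the derivatives are those of Dupire \cite{Dupire,CF}. This is the dynamic programming equation of control problems and zero-sum games whose data depend on the history of the state.

Ekren, Keller, Touzi \& Zhang \cite{EKTZ} and Ekren, Touzi \& Zhang \cite{ETZ} introduced $\cP_L$-viscosity solutions, whose test functions are tangent in mean. Ren, Touzi \& Zhang \cite{RTZ} proved comparison for this notion in the degenerate fully nonlinear case, with two restrictions. The semisolutions must be bounded and uniformly continuous for an $\mathbb L^p$ distance $d_p$. Moreover, $G$ must be $d_p$-uniformly continuous in the path uniformly in its other arguments, which prevents the volatility from depending on the path. Ren \& Rosestolato \cite{RR} later reached semicontinuous semisolutions, for a modified definition and under strong assumptions.

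The strongest results known to us concern the Crandall-Lions notion, with pointwise tangency. Zhou \cite{Zhou} treated Bellman equations with coefficients Lipschitz in the uniform norm, and obtained uniqueness among Lipschitz functionals. Tang \& Zhou \cite{TZ} extended the method to general $G$ under the structure condition of Crandall, Ishii \& Lions \cite{CIL}. The path-dependent maximum principle of \cite{Zhou} requires the semisolutions to have a modulus of continuity in time along flat extensions of the path, and such a modulus also enters the theory of \cite{TZ}. See also \cite{CGRR,ZTZ}. For volatilities which are not Lipschitz, the closest result is probabilistic. Kulik \& Scheutzow \cite{KS} proved weak uniqueness for non-degenerate delay equations whose volatility is H\"older continuous of order larger than $1/2$.

Our contribution has three parts.
\begin{itemize}
\item Under the structure condition, comparison holds between any upper semicontinuous subsolution and lower semicontinuous supersolution with polynomial growth (Theorem \ref{thm:deg}). No modulus is required of the semisolutions, in time or in the path, nor of the terminal data. This contains the theorem of \cite{RTZ}, and applies as well to the notion of \cite{Zhou,TZ}.
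\item For uniformly elliptic Isaacs equations, the same conclusion holds as soon as the diffusion coefficients have a modulus $\rho$ with $\liminf_{r\to0}\rho(r)/\sqrt r=0$ (Theorem \ref{thm:ell}).
\item This condition is necessary (Theorem \ref{thm:half} and Corollary \ref{cor:iff}). For linear equations, uniqueness may fail at every H\"older exponent below $1/2$, even in the class of solutions considered in \cite{RTZ} (Theorem \ref{thm:lin}). Hence the exponent in \cite{KS} cannot be lowered, at least for time-dependent coefficients.
\end{itemize}

As in \cite{RTZ}, we regularize the semisolutions and then pass to finite dimensions. Our regularization produces compactness instead of smoothness: we subtract a supersolution of an extremal equation which has compact sublevel sets. It is related to the compact sets of paths used for first order equations \cite{Luk,Gom}, and to the entropy penalization on spaces of measures \cite{DS}. The use of a smooth gauge, the forward form of the Borwein-Preiss principle \cite{BP}, and the maximization over paths with a given endpoint come from \cite{Zhou}. In the elliptic case we combine a barrier with a matrix inequality of Ishii \& Lions \cite{IL} and the exponential change of unknown familiar from quadratic equations \cite{Kob}. This is an analytic counterpart of the coupling in \cite{KS}. The linear counterexample brings information from arbitrarily small scales, in the spirit of Tsirelson \cite{Tsi}. The critical one borrows from refereed games \cite{FK} the idea of letting two opponents expose each other's false reports.

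Sections \ref{sec:not} and \ref{sec:pre} contain the notations and the tools, and Section \ref{sec:main} the statements. The regularization is built in Section \ref{sec:reg} and applied in Section \ref{sec:comp}. Section \ref{sec:cex} is devoted to the counterexamples.

\section{Notations}\label{sec:not}

Let $\O:=\{\o\in C([0,T];\R^d):\o_0=0\}$, with canonical process $B$, and $\|\o\|_t:=\sup_{s\le t}|\o_s|$. We write $\th=(t,\o)$ for points of $\Th:=[0,T]\times\O$, identify $(t,\o)$ with $(t,\o_{t\we\cdot})$, and put ${\bf0}:=(0,0)$. For $1\le p<\infty$,
\begin{align*}
d_\infty(\th,\th')&:=|t-t'|+\|\o_{t\we\cdot}-\o'_{t'\we\cdot}\|_T,\\
d_p(\th,\th')&:=|t-t'|+\Big(|\o_t-\o'_{t'}|^p+\int_0^T|\o_{t\we s}-\o'_{t'\we s}|^pds\Big)^{1/p}.
\end{align*}
Then $d_1\le Cd_p\le Cd_\infty$, and $(\Th,d_\infty)$ is complete. Topological notions refer to $d_\infty$ unless otherwise stated. Let $\Th_s:=\{\th:t\ge s\}$. The closed set of {\it extensions} of $\th$ is
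\[
\Th(\th):=\{\th'\in\Th_t:\o'=\o\mbox{ on }[0,t]\}.
\]
For a function $u$ on $\Th$, let $u^\th(s,\o'):=u(t+s,\o\otimes_t\o')$, where $\o\otimes_t\o'$ is the concatenation at time $t$.

For $L>0$, $\cP_L$ is the set of laws of continuous semimartingales whose drift and diffusion are bounded by $L$. We set $H_\d:=\d\we\inf\{s:|B_s|\ge\d\}$. Symmetric matrices carry the operator norm. A {\it modulus} is a nondecreasing function $\rho\ge0$ on $[0,\infty)$ with $\rho(0+)=0$. The constant $C$ may vary from one occurrence to the next.

\section{Preliminaries}\label{sec:pre}

We first recall the definition used in \cite{RTZ}. Let $\phi^{\a,\b,\g}(s,\o):=\a s+\b\cdot\o_s+\frac12\o_s^{\rm T}\g\o_s$. For $t<T$, the set $\underline\cJ_Lu(\th)$ consists of the triples $(\a,\b,\g)$ such that, for some $\d>0$,
\[
\E^\P\big[(u^\th-\phi^{\a,\b,\g})(\tau,B)\big]\le u(\th)\quad\mbox{for all }\P\in\cP_L\mbox{ and stopping times }\tau\le H_\d.
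\]
An upper semicontinuous (u.s.c.) function $u$ is a {\it $\cP_L$-viscosity subsolution} of \eqref{PPDE} if $-\a-G(\th,u(\th),\b,\g)\le0$ for all such $\th$ and $(\a,\b,\g)$. Supersolutions are lower semicontinuous (l.s.c.) and are defined symmetrically, here and below.

We prove comparison for a weaker notion. A {\it test function at $\hat\th$}, where $\hat t<T$, is a non-anticipative functional $\f(t,\o)$, defined for $t\ge\hat t$ and c\`adl\`ag $\o$ with $(t,\o)$ near $\hat\th$, which is continuous together with its Dupire derivatives $\pa_t\f,\pa_\o\f,\pa^2_{\o\o}\f$.

\begin{defn}\label{def:CL}
A u.s.c.\ function $u:\Th\to\R$ is a {\it viscosity subsolution} of \eqref{PPDE} if
\[
-\pa_t\f(\hat\th)-G\big(\hat\th,u(\hat\th),\pa_\o\f(\hat\th),\pa^2_{\o\o}\f(\hat\th)\big)\le0
\]
whenever $\f$ is a test function at $\hat\th$ and $u-\f$ has a local maximum on $\Th_{\hat t}$ at $\hat\th$.
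\end{defn}

If $s\le\hat t$, any continuous function of $\o_{s\we\cdot}$ is a test function at $\hat\th$ with vanishing derivatives. Indeed, by Tietze's theorem it extends to c\`adl\`ag paths as a continuous function of $\o|_{[0,s)}$.

The next functional is a variant of the gauge of \cite{Zhou}. Fix a smooth $\zeta:[0,1]\to[\frac12,1]$ with $\zeta=\frac12$ near $0$ and $\zeta(s)=s$ on $[\frac34,1]$. Define
\[
N(t,\o):=\|\o\|_t\,\zeta\big(|\o_t|/\|\o\|_t\big),\qquad N(t,\o):=0\ \mbox{ if }\|\o\|_t=0.
\]

\begin{lem}\label{lem:N}
We have $\frac12\|\o\|_t\le N\le\|\o\|_t$. For $q\ge4$, $N^q$ is a test function at every point, with $\pa_tN^q=0$, $|\pa_\o N^q|\le C_qN^{q-1}$ and $|\pa^2_{\o\o}N^q|\le C_qN^{q-2}$.
\end{lem}

\begin{proof}
A flat extension changes neither $m:=\|\o\|_t$ nor $x:=\o_t$. Under a small vertical perturbation, $m$ stays constant if $|x|<m$, and $N$ stays equal to $|x|$ if $|x|>\frac34m$. Hence, for $m>0$, the vertical derivatives of $N$ are the $x$-derivatives of $m\zeta(|x|/m)$ at fixed $m$. These are continuous in $(m,x)$ and homogeneous of degrees $0$ and $-1$. At $m=0$ the derivatives of $N^q$ vanish.
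\end{proof}

For $t\ge t'$ we put $\Gamma(\th,\th'):=(t-t')^2+N^4(t,\o-\o'_{t'\we\cdot})$, so that $d_\infty\le\Gamma^{1/2}+2\Gamma^{1/4}$.

\begin{rem}\label{rem:cut}
Multiplication by a cut-off function of $\Gamma(\cdot,\hat\th)$ makes a test function globally defined, with bounded derivatives. If $u$ has polynomial growth from above, adding $C(\Gamma+\Gamma^m)(\cdot,\hat\th)$ then makes the maximum global on $\Th_{\hat t}$. The derivatives at $\hat\th$ do not change. Thus such subsolutions in the sense of \cite{Zhou,TZ} satisfy Definition \ref{def:CL}. Those papers do not impose $\o_0=0$, but this plays no role in our proofs.
\end{rem}

\begin{lem}\label{lem:PL}
For any $L>0$ and continuous $G$, a $\cP_L$-viscosity subsolution is a viscosity subsolution.
\end{lem}

\begin{proof}
Let $\f$ and $\hat\th$ be as in Definition \ref{def:CL}, let $(\a,\b,\g)$ be the derivatives of $\f$ at $\hat\th$, and let $\e>0$. By the functional It\^o formula \cite{Dupire,CF} and the continuity of the derivatives, $\f^{\hat\th}-\phi^{\a+\e,\b,\g}$ stopped at $H_\d$ is a supermartingale under every $\P\in\cP_L$ when $\d$ is small. Hence $(\a+\e,\b,\g)\in\underline\cJ_Lu(\hat\th)$. Let $\e\to0$.
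\end{proof}

\begin{lem}[\cite{BP,Zhou}]\label{lem:BP}
Let $F\subset\Th$ be closed and bounded, $f:F\to\R$ u.s.c.\ and bounded above, $\th_0\in F$ and $c>0$. There are points $\th^*,\th_1,\th_2,\dots$ in $F$ with $t_i\le t^*$ for all $i\ge0$, such that $f(\th^*)\ge f(\th_0)$ and $\th^*$ maximizes $f-c\sum_{i\ge0}2^{-i}\Gamma(\cdot,\th_i)$ on $F\cap\Th_{t^*}$.
\end{lem}

\begin{proof}
Put $f_i:=f-c\sum_{k<i}2^{-k}\Gamma(\cdot,\th_k)$. For $i\ge1$, choose a $4^{-i}$-maximizer $\th_i$ of $f_i$ on $F\cap\Th_{t_{i-1}}$ with $f_i(\th_i)\ge f_i(\th_{i-1})=f_{i-1}(\th_{i-1})$. Then
\[
c2^{-i}\Gamma(\th_{i+1},\th_i)\le f_i(\th_{i+1})-f_i(\th_i)\le4^{-i},
\]
so $\th_i$ converges to some $\th^*$. Let $m$ be the increasing limit of $f_i(\th_i)$. By semicontinuity, $f_i(\th^*)\ge m\ge f(\th_0)$ for all $i$, while $f_i\le m+4^{-i}$ on $F\cap\Th_{t^*}$ for $i\ge1$. Let $i\to\infty$.
\end{proof}

Finally we state the parabolic theorem of sums with time reversed. Here $J^\pm$ denote the usual parabolic semijets and $\bar J^\pm$ their closures.

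\begin{lem}[{\cite[Theorem 8.3]{CIL}}]\label{lem:CIL}
Let $\bar u$ and $-\bar v$ be real u.s.c.\ functions on $I\times O$ and $I\times O'$, where $I\subset\R$ and $O,O'\subset\R^d$ are open. Let $\psi$ be a quadratic polynomial with $D^2\psi=k{\rm I}$, $k>0$. Suppose that $\bar u(t,x)-\bar v(t,x')-\psi(x-x')$ is maximal at $(\hat t,\hat x,\hat x')$. Suppose also that, for $w\in\{\bar u,-\bar v\}$ and $(\a,q,X)\in J^+w(t,x)$, the number $\a$ is bounded below when $w(t,x)$, $q$ and $X$ are bounded. Then, with $p:=D\psi(\hat x-\hat x')$, there are $(\a,p,X)\in\bar J^+\bar u(\hat t,\hat x)$ and $(\a,p,Y)\in\bar J^-\bar v(\hat t,\hat x')$ such that
\begin{equation}\label{XY}
-3k\begin{pmatrix}{\rm I}&0\\0&{\rm I}\end{pmatrix}\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le3k\begin{pmatrix}{\rm I}&-{\rm I}\\-{\rm I}&{\rm I}\end{pmatrix}.
\end{equation}
\end{lem}

\section{Main results}\label{sec:main}

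\begin{assum}\label{A0}
The function $G$ is continuous and nondecreasing in $\g$. For some constant $L_0$ and all $y\ge y'$,
\[
G(\th,y,z,\g)-G(\th,y',z',\g')\le L_0\big(y-y'+(1+\|\o\|_t)|z-z'|+(1+\|\o\|_t)^2|\g-\g'|\big).
\]
\end{assum}

The next two assumptions are alternatives. They are required for every compact $K\subset\Th$ and every $M>0$, with constants and moduli depending on $(K,M)$. In both of them,
\[
\th=(t,\o)\in K,\quad\th'=(t,\eta)\in K,\quad r:=\|\o-\eta\|_t,\quad|y|\le M.
\]

\begin{assum}\label{AS}
There is a modulus $\rho_0$ such that, whenever $k>0$, $p=k(\o_t-\eta_t)$ and $X,Y$ satisfy \eqref{XY},
\[
G(\th,y,p,X)-G(\th',y,p,Y)\le\rho_0(kr^2+r).
\]
\end{assum}

\begin{assum}\label{AU}
There are constants $\l,C>0$ and moduli $\rho,\rho_0$ such that:

\noindent{\rm(i)} $G(\th,y,z,\g+\g')-G(\th,y,z,\g)\ge\l\tr\g'$ for $\g'\ge0$;

\noindent{\rm(ii)} $|G(\th,y,\mu z,\mu\g)-\mu G(\th,y,z,\g)|\le C|\mu-1|(1+|z|)$ for $\mu\in[\frac12,2]$;

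\noindent{\rm(iii)} $|G(\th,y,z,\g)-G(\th',y,z,\g)|\le\rho(r)|\g|+\rho_0(r)(1+|z|)$.
\end{assum}

Assumptions \ref{A0} and \ref{AS} are those of \cite{TZ}, slightly weakened. They follow from the hypotheses of \cite{RTZ}, since \eqref{XY} implies $X\le Y$ and $d_p\le Cd_\infty$.

\begin{eg}
Consider the Isaacs nonlinearity
\[
G=\inf_i\sup_j\Big\{\tfrac12\tr\big(\si_{ij}\si_{ij}^{\rm T}(\th)\g\big)+f_{ij}(\th,y,z)\Big\}.
\]
Suppose that, uniformly in $(i,j)$, the coefficients are continuous, $\si_{ij}$ has linear growth, $f_{ij}$ is Lipschitz in $(y,z)$, and $f_{ij}(\cdot,0,0)$ is locally bounded. Assumption \ref{AS} holds if $\si_{ij}$ is Lipschitz in the path and $|f_{ij}(\th,y,z)-f_{ij}(\th',y,z)|\le\rho_0((1+|z|)r)$. Assumption \ref{AU} holds if $\si_{ij}\si_{ij}^{\rm T}\ge2\l{\rm I}$ and this difference is at most $\rho_0(r)(1+|z|)$. In that case $\rho$ is a multiple of the modulus of $\si_{ij}\si_{ij}^{\rm T}$ in the path.
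\end{eg}

We say that {\it comparison holds} for \eqref{PPDE} if $u\le v$ on $\Th$ whenever $u$ is a viscosity subsolution, $v$ is a viscosity supersolution, $u(T,\cdot)\le v(T,\cdot)$, and $u,-v\le C(1+\|\o\|_t^m)$ for some $C,m$. By Lemma \ref{lem:PL} and Remark \ref{rem:cut}, this covers $\cP_L$-viscosity semisolutions for every $L$, and those of \cite{Zhou,TZ}.

\begin{thm}\label{thm:deg}
Under Assumptions \ref{A0} and \ref{AS}, comparison holds.
\end{thm}

\begin{thm}\label{thm:ell}
Under Assumptions \ref{A0} and \ref{AU}, comparison holds provided that, for every $(K,M)$,
\begin{equation}\label{crit}
\liminf_{r\to0}\frac{\rho(r)}{\sqrt r}=0.
\end{equation}
\end{thm}

The two counterexamples are in dimension one. They hold for the more demanding $\cP_L$ notion, for every $L\ge2$.

\begin{thm}\label{thm:lin}
For every $\a\in(0,\frac12)$ there is a function $\si:\Th\to[\frac34,\frac54]$, $\a$-H\"older continuous for $d_1$, such that the equation
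\[
-\pa_tu-\tfrac12\si^2(\th)\,\pa^2_{\o\o}u=0
\]
has two distinct bounded, $d_1$-uniformly continuous $\cP_L$-viscosity solutions with the same terminal value. Moreover, uniqueness in law fails for $dX_t=\si(t,X)dW_t$, $X_0=0$.
\end{thm}

\begin{thm}\label{thm:half}
For every $c>0$ there are a continuous $b:[0,T]\to[-\frac14,\frac14]$ and a function $a:\Th\to[\frac34,\frac54]$ with $|a(\th)-a(\th')|\le c\,(d_\infty(\th,\th')\we1)^{1/2}$, such that the Isaacs equation
\begin{equation}\label{Isaacs}
-\pa_tu-\tfrac12a(\th)\,\pa^2_{\o\o}u-\tfrac12b(t)\,|\pa^2_{\o\o}u|=0
\end{equation}
has a bounded $\cP_L$-viscosity subsolution $u$ and a bounded $\cP_L$-viscosity supersolution $v$ with $u(T,\cdot)\le v(T,\cdot)$ and $u({\bf0})>v({\bf0})$.
\end{thm}

\begin{cor}\label{cor:iff}
Let $d\ge1$ and let $\rho$ be a modulus. Comparison holds for every $G$ satisfying Assumptions \ref{A0} and \ref{AU} with this $\rho$ if and only if \eqref{crit} holds.
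\end{cor}

\begin{rem}\label{rem:open}
Without Assumption \ref{AU} (ii), we show at the end of Section \ref{sec:comp} that comparison still holds if $\rho_0=\rho$ and $\liminf_{r\to0}\rho(r)r^{-2/3}=0$. We do not know the optimal exponent for this larger class; it lies in $[\frac12,\frac23]$. Nor do we decide the borderline case $\rho(r)=C\sqrt r$ within the subclasses of linear or Bellman equations.
\end{rem}

\begin{rem}\label{rem:mono}
Multiplying the unknown by $e^{L_0t}$ replaces $G$ by $-L_0y+e^{L_0t}G(\th,e^{-L_0t}(y,z,\g))$, and preserves all our assumptions up to constant factors. In Sections \ref{sec:reg} and \ref{sec:comp} we therefore assume that $G$ is nonincreasing in $y$.
\end{rem}

\section{Regularization}\label{sec:reg}

In this section we fix $\th_0=(t_0,\o^0)$ with $t_0<T$, and we work under Assumption \ref{A0}.

\begin{defn}
Let $F(\th,y,z,\g)$ be continuous. A function $w:\Th(\th_0)\to[-\infty,\infty)$ is a {\it tight subsolution for $F$} if it has the following two properties.

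\noindent(a) The sets $\{w\ge c\}$, $c\in\R$, are compact.

\noindent(b) Let $\hat t<T$, $w(\hat\th)>-\infty$ and $\psi\in C^2(\R^{1+d})$. If $w(t,\o)-\psi(t,\o_t)$ has a local maximum on $\Th(\hat\th)$ at $\hat\th$, then $-\pa_t\psi-F(\hat\th,w(\hat\th),D\psi,D^2\psi)\le0$ at $(\hat t,\hat\o_{\hat t})$.
\end{defn}

In particular $w$ is u.s.c.\ and bounded above. Tight supersolutions are defined symmetrically.

\subsection{A penalization with compact sublevel sets}

Consider the sublinear operator
\[
\cL\f:=\pa_t\f+L_0(1+\|\o\|_t)|\pa_\o\f|+L_0(1+\|\o\|_t)^2|\pa^2_{\o\o}\f|.
\]
For an interval $I=[s,s+h]$, let $W_I(t,\o):=0$ if $t\le s$, and otherwise
\[
W_I(t,\o):=e^{-(\bar t-s)/h}N^4(\bar t,\o-\o_{s\we\cdot}),\qquad\bar t:=t\we(s+h).
\]
Let $\mathcal I_j$ be the partition of $[t_0,T]$ into $2^j$ equal intervals. Fix $q\ge6$ larger than the growth exponent $m$ of the semisolutions. Define, on $\Th_{t_0}$,
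\[
V^n:=e^{c(T-t)}(1+N^q)+\sum_{j=0}^n2^{j/2}\sum_{I\in\mathcal I_j}W_I,\qquad V:=\sup_nV^n.
\]
The function $V$ is l.s.c., and $V(\th_0)<\infty$.

\begin{lem}\label{lem:V}
{\rm(i)} Each $V^n$ is a test function at every point with $t_0\le t<T$. If $c$ is large enough, then $\cL V^n\le-1$ for all $n$.

\noindent{\rm(ii)} If $\th_n\in\Th_{t_0}$, $\|\o^n-\o^0\|_{t_0}\to0$ and $\sup_nV^n(\th_n)<\infty$, then $(\th_n)$ has a convergent subsequence.
\end{lem}

\begin{proof}
(i) Test functions are only considered forward in time. So $W_I$ is a test function everywhere, and its derivatives vanish unless $s\le t<s+h$. For such $t$, write $\tilde N:=N(t,\o-\o_{s\we\cdot})\le2\|\o\|_t$. Lemma \ref{lem:N} gives
\[
\cL W_I\le-\frac{\tilde N^4}{eh}+C(1+\|\o\|_t)^3\tilde N^2\le Ch(1+\|\o\|_t)^6.
\]
At a given time only one interval of each $\mathcal I_j$ contributes, and $\sum_j2^{j/2}2^{-j}<\infty$. Hence, for large $c$,
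\[
\cL V^n\le(C-c)(1+N^q)+C(1+\|\o\|_t)^6\le-1.
\]
(ii) For $n\ge j$, the path $\o^n_{t_n\we\cdot}$ oscillates by at most $C2^{-j/8}$ on each interval of $\mathcal I_j$. Apply the Arzel\`a-Ascoli theorem.
\end{proof}

\subsection{Viscosity property of the regularized semisolutions}

\begin{prop}\label{prop:tight}
Let $u\le C(1+\|\o\|_t^m)$ be a viscosity subsolution of \eqref{PPDE}, and let $\e>0$. Then $\tilde u:=u-\e V$, restricted to $\Th(\th_0)$, is a tight subsolution for $G-\e$.
\end{prop}

\begin{proof}
The function $\tilde u$ is u.s.c. Since $q>m$, the function $u-\frac\e2V$ is bounded above. So $V$ is bounded on each set $\{\tilde u\ge c\}$, and (a) follows from Lemma \ref{lem:V} (ii).

Let $\hat\th$ and $\psi$ be as in (b). Choose $\d<T-\hat t$ such that $\hat\th$ maximizes $\tilde u-\psi$ on $F\cap\Th(\hat\th)$, where $F:=\{\th\in\Th_{\hat t}:d_\infty(\th,\hat\th)\le\d\}$. Apply Lemma \ref{lem:BP} on $F$, with initial point $\hat\th$ and $c=1/n$, to
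\[
f_n:=u-\e V^n-\psi-\Gamma(\cdot,\hat\th)-n\|\o-\hat\o\|_{\hat t}.
\]
We obtain a point $\th_n$, and a test function $\Pi_n$ at $\th_n$ whose derivatives are $O(1/n)$ on $F$. The point $\th_n$ maximizes $f_n-\Pi_n$ on $F\cap\Th_{t_n}$, and
\begin{equation}\label{fn}
f_n(\th_n)\ge f_n(\hat\th)\ge(\tilde u-\psi)(\hat\th).
\end{equation}
Thus $V^n(\th_n)$ and $n\|\o^n-\hat\o\|_{\hat t}$ are bounded. By Lemma \ref{lem:V} (ii), a subsequence of $(\th_n)$ converges to some $\th^*\in F\cap\Th(\hat\th)$.

Put $y_n:=(u-\e V^n)(\th_n)$. For each $k$ we have $\limsup y_n\le(u-\e V^k)(\th^*)$, and therefore $\limsup y_n\le\tilde u(\th^*)$. Now \eqref{fn} gives
\[
(\tilde u-\psi)(\th^*)-\Gamma(\th^*,\hat\th)\ge(\tilde u-\psi)(\hat\th).
\]
Hence $\th^*=\hat\th$, and $y_n\to\tilde u(\hat\th)$.

For large $n$ we may thus test $u$ at $\th_n$ with $\e V^n+\f_n$, where
\[
\f_n:=\psi+\Gamma(\cdot,\hat\th)+n\|\o-\hat\o\|_{\hat t}+\Pi_n.
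\]
Since $u(\th_n)\ge y_n$ and $G$ is nonincreasing in $y$, Assumption \ref{A0} yields, at $\th_n$,
\[
-\pa_t\f_n-G(\th_n,y_n,\pa_\o\f_n,\pa^2_{\o\o}\f_n)\le\e\cL V^n\le-\e.
\]
The derivatives of $\f_n$ at $\th_n$ converge to those of $\psi$ at $(\hat t,\hat\o_{\hat t})$, which proves (b).
\end{proof}

\subsection{Reduction to finite dimensions}

\begin{prop}\label{prop:sums}
Let $w$ be a tight subsolution for $F$, and $w'$ a tight supersolution for $F'$. Let $\hat\th=(\hat t,\hat\o)$ and $\hat\th'=(\hat t,\hat\eta)$, with $\hat t<T$, be points where $w$ and $w'$ are respectively finite. Let $\psi$ be a quadratic polynomial with $D^2\psi=k{\rm I}$, $k>0$. Suppose that
\[
w(t,\o)-w'(t,\eta)-\psi(\o_t-\eta_t),\qquad(t,\o)\in\Th(\hat\th),\quad(t,\eta)\in\Th(\hat\th'),
\]
has a local maximum at $(\hat t,\hat\o,\hat\eta)$. Then, with $p:=D\psi(\hat\o_{\hat t}-\hat\eta_{\hat t})$, there are $X,Y$ satisfying \eqref{XY} and
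\[
F(\hat\th,w(\hat\th),p,X)\ge F'(\hat\th',w'(\hat\th'),p,Y).
\]
\end{prop}

\begin{proof}
Let $\hat x:=\hat\o_{\hat t}$ and $\hat x':=\hat\eta_{\hat t}$. Let $E$ and $E'$ be the sets of extensions of $\hat\th$ and $\hat\th'$ whose time is at most $\hat t+\d$ and whose path, after $\hat t$, stays within distance $\d$ of $\hat x$ and $\hat x'$ respectively. Take $\d<T-\hat t$ so small that the maximum is global on these sets. For a large constant $A$, define
\begin{align*}
\bar u(t,x)&:=(-A)\vee\sup\{w(t,\o):(t,\o)\in E,\ \o_t=x\},\\
\bar v(t,x)&:=A\we\inf\{w'(t,\eta):(t,\eta)\in E',\ \eta_t=x\},
\end{align*}
with $\sup\emptyset=-\infty$ and $\inf\emptyset=+\infty$. By (a), the functions $\bar u$ and $-\bar v$ are u.s.c. For large $A$ we have $\bar u(\hat t,\hat x)=w(\hat\th)>-A$ and $\bar v(\hat t,\hat x')=w'(\hat\th')<A$. Moreover $(\hat t,\hat x,\hat x')$ maximizes $\bar u(t,x)-\bar v(t,x')-\psi(x-x')$ on the open set where $|t-\hat t|$, $|x-\hat x|$ and $|x'-\hat x'|$ are less than $\d$.

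Let $(\a,q,X)\in J^+\bar u(t,x)$, with $|t-\hat t|<\d$ and $|x-\hat x|<\d$. If $\bar u(t,x)=-A$, then $(t,x)$ is a minimum point and $\a=0$. Otherwise the supremum is attained at a point $\th$ of the compact set $E\cap\{w\ge-A\}$. All extensions of $\th$ close to $\th$ belong to $E$. Apply (b) to the polynomial with coefficients $(\a+\e,q,X+\e{\rm I})$ and let $\e\to0$. This gives
\begin{equation}\label{jet}
-\a\le F(\th,\bar u(t,x),q,X).
\end{equation}
The symmetric statement holds for $\bar v$, so Lemma \ref{lem:CIL} applies.

Along a sequence of jets of $\bar u$ converging to $(\a,p,X)$, the points $\th$ in \eqref{jet} converge to $\hat\th$. Indeed, they stay in a compact subset of $E$, and $\hat\th$ is the only point of $E$ with time $\hat t$. Hence $-\a\le F(\hat\th,w(\hat\th),p,X)$. Similarly, $-\a\ge F'(\hat\th',w'(\hat\th'),p,Y)$.
\end{proof}

\section{Comparison results}\label{sec:comp}

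Both proofs start in the same way. Suppose that $(u-v)(\th_0)>0$, so that $t_0<T$. Fix $\e>0$ so small that $\tilde u:=u-\e V$ and $\tilde v:=v+\e V$ satisfy
\[
m_0:=\max_{\Th(\th_0)}(\tilde u-\tilde v)>0.
\]
By Proposition \ref{prop:tight}, $\tilde u$ is a tight subsolution for $G-\e$, and $\tilde v$ is a tight supersolution for $G+\e$. Choose $M$ with $\tilde u\le M$ and $\tilde v\ge-M$. The set
\[
K:=\{\tilde u\ge-M-1\}\cup\{\tilde v\le M+1\}
\]
is compact, and we use Assumption \ref{AS} or \ref{AU} with $(K,M+1)$. By compactness and semicontinuity,
\begin{equation}\label{diag}
\limsup_{r\to0}\ \sup\big\{\tilde u(t,\o)-\tilde v(t,\eta):(t,\o),(t,\eta)\in K,\ \|\o-\eta\|_t\le r\big\}\le m_0.
\end{equation}
For the same reason, and since $\tilde u\le\tilde v$ at time $T$, there is $r_0>0$ such that
\begin{equation}\label{term}
\tilde u(T,\o)-\tilde v(T,\eta)<m_0/2\quad\mbox{if }(T,\o),(T,\eta)\in K\mbox{ and }\|\o-\eta\|_T\le r_0.
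\end{equation}

\medskip\noindent{\bf Proof of Theorem \ref{thm:deg}.}
We treat the distance between the two paths as an additional variable. For $n>2/m_0$, maximize
\[
\tilde u(t,\o)-\tilde v(t,\eta)-n\Big(\frac{4|\o_t-\eta_t|^2}{r}+r\Big)
\]
over $(t,\o),(t,\eta)\in\Th(\th_0)$ and $r\ge\|\o-\eta\|_t\vee n^{-2}$. The supremum is at least $m_0-1/n>m_0/2$. Where the expression is positive, both points lie in $K$ and $r\le2M/n$. So the maximum is attained, at some $\th_n=(t_n,\o^n)$, $\th_n'=(t_n,\eta^n)$ and $r_n$. By \eqref{diag} we have $nr_n\to0$. By \eqref{term}, $t_n<T$ for large $n$.

Let $z_n:=\o^n_{t_n}-\eta^n_{t_n}$. Increasing $r$ is always allowed, so optimality in $r$ forces $r_n\ge2|z_n|$. Consequently, all pairs of extensions close to $(\th_n,\th_n')$ still satisfy $\|\o-\eta\|_t\le r_n$. Proposition \ref{prop:sums} therefore applies with $k=8n/r_n$ and $p=kz_n$. Since $y:=\tilde u(\th_n)\ge\tilde v(\th_n')$ and $G$ is nonincreasing in $y$, we obtain
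\[
2\e\le G(\th_n,y,p,X)-G(\th_n',y,p,Y)\le\rho_0(8nr_n+r_n).
\]
The right-hand side tends to $0$, a contradiction.\qed

\medskip
The next lemma is a form of an inequality of \cite{IL}.

\begin{lem}\label{lem:matrix}
If \eqref{XY} holds, then $X\le Y$ and $|X|^2\le6k\tr(Y-X)$.
\end{lem}

\begin{proof}
Let $e$ be a unit vector, $x:=e^{\rm T}Xe$ and $s:=e^{\rm T}(Y-X)e$. Testing \eqref{XY} on $(e,0)$ and $(e,e)$ gives $|x|\le3k$ and $s\ge0$. Thus $X\le Y$ and $s\le\tr(Y-X)$. Testing on $((1+\tau)e,e)$ gives $2\tau x\le s+6k\tau^2$ for all $\tau\in\R$. Hence $x^2\le6ks$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:ell}.}
Replacing $\rho(r)$ by $\rho(r)+r$, we may assume that $\rho(r)>0$ for $r>0$. The constants below do not depend on the parameters $\k,r,\b$.

\smallskip\noindent{\bf 1.}
For small $\k>0$, let $\Phi$ be a smooth increasing diffeomorphism of $\R$ which equals $(e^{\k y}-1)/\k$ on $[-M-1,M+1]$. On this interval, $0\le\Phi(y)-y\le C\k$. We take $\k$ so small that $C\k<1\we(m_0/2)$ and $e^{\k(M+1)}\le2$.

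Composing test functions with $\Phi^{-1}$ shows that $\Phi(\tilde u)$ is a tight subsolution for a continuous nonlinearity $F$. For $|y|\le M+1$ it is given by
\[
F(\th,\Phi(y),z,\g)=\mu^{-1}\big[G(\th,y,\mu z,\mu\g-\k\mu^2zz^{\rm T})-\e\big],\qquad\mu:=e^{-\k y}.
\]
By Assumption \ref{AU} (i) and (ii), for $\th\in K$,
\begin{equation}\label{F}
F(\th,\Phi(y),z,\g)\le G(\th,y,z,\g)-\tfrac12\l\k|z|^2+C\k(1+|z|).
\end{equation}

\noindent{\bf 2.}
For $r\le r_0$ and $\b>0$, let $\psi(z):=-\b\log(1-|z|^2/r^2)$ if $|z|<r$, and $\psi(z):=+\infty$ otherwise. Maximize
\[
\Phi(\tilde u(t,\o))-\tilde v(t,\eta)-\psi(\o_t-\eta_t)\quad\mbox{subject to}\quad\|\o-\eta\|_t\le r.
\]
The supremum is at least $m_0$, and positive values occur only on $K\times K$. So the maximum is attained, at some $\th=(t,\o)$ and $\th'=(t,\eta)$. We have $\tilde u(\th)-\tilde v(\th')\ge m_0/2$, and thus $t<T$ by \eqref{term}. Since $z:=\o_t-\eta_t$ satisfies $|z|<r$, the constraint holds for all nearby pairs of extensions.

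Let $p:=D\psi(z)=2\b z/(r^2-|z|^2)$. Then
\[
D^2\psi(z)=\frac{2\b+p\cdot z}{r^2}\,{\rm I}+\frac{pp^{\rm T}}{\b}<k{\rm I},\qquad\mbox{where }k:=\frac{4\b}{r^2}+\frac{2|p|^2}{\b}.
\]
Near $z$, the function $\psi$ therefore lies below the tangent quadratic polynomial with Hessian $k{\rm I}$, and Proposition \ref{prop:sums} applies. By \eqref{F}, the monotonicity of $G$ in $y$, and Assumption \ref{AU} (i) and (iii),
\begin{equation}\label{key}
\e+\tfrac12\l\k|p|^2\le\big(C\k+\rho_0(r)\big)(1+|p|)+\rho(r)|X|-\l\tr(Y-X).
\end{equation}

\noindent{\bf 3.}
By Lemma \ref{lem:matrix}, the last two terms add up to at most $3k\rho(r)^2/(2\l)$. With the choice $\b:=12\rho(r)^2/(\l^2\k)$, this quantity equals
\[
\frac{\l\k}4|p|^2+\frac{72\rho(r)^4}{\l^3\k r^2}.
\]
Young's inequality absorbs the term linear in $|p|$, and leaves
\begin{equation}\label{final}
\e\le C\k+\rho_0(r)+\frac{(C\k+\rho_0(r))^2}{\l\k}+\frac{72}{\l^3\k}\Big(\frac{\rho(r)}{\sqrt r}\Big)^4.
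\end{equation}
Let $r\to0$ along a sequence given by \eqref{crit}, and then let $\k\to0$. We obtain $\e\le0$, a contradiction.\qed

\medskip\noindent{\bf Proof of the claim in Remark \ref{rem:open}.}
Without Assumption \ref{AU} (ii), Assumption \ref{A0} still gives \eqref{F} with an additional term $C\k|\g|$. Take $\k=\rho(r)=\rho_0(r)$. Then \eqref{key} holds with $\rho(r)|X|$ replaced by $C\rho(r)|X|$, and \eqref{final} becomes $\e\le C\rho(r)+C\rho(r)^3r^{-2}$. This is impossible when $\liminf_{r\to0}\rho(r)r^{-2/3}=0$.\qed

\section{Counterexamples}\label{sec:cex}

Let $d=1$ and $[x]:=((-1)\vee x)\we1$. By Brownian scaling it suffices to treat one value of $T$. Put
\[
h_j:=2^{-j},\qquad\l_j:=h_j^{7/4},\qquad l_j:=h_j+\sum_{i\ge j}2^{i-j}\l_i,\qquad T:=l_0.
\]
Then $l_j=2l_{j+1}+\l_j$ and $l_j-h_j\le3\l_j$.

The {\it block} of generation $0$ is $[0,T]$. A block $K=[s_K,t_K]$ of generation $j$ has length $l_j$. We cut it, from left to right, into two blocks $K',K''$ of generation $j+1$, its {\it children}, and an interval $I_K$ of length $\l_j$, its {\it slot}. Let $\ell(t)$ be the measure of the part of $[0,t]$ which lies in no slot. Then $\ell$ increases by $h_j$ on each block of generation $j$, and $\ell(T)=1$.

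A {\it martingale law} is a law under which $B$ is a martingale with $d\qv_s/ds\le4$. These laws form a weakly compact subset of $\cP_2$. We use three standard facts, see \cite[Chapter 6]{SV}. An SDE with bounded continuous coefficient has a weak solution. Upper and lower bounds on $d\qv_s/ds$ by bounded continuous functionals pass to weak limits. Martingale laws can be pasted along measurable kernels.

\begin{lem}\label{lem:ver}
Let $u$ be a bounded Borel function, let $F(\cdot,\g)$ be bounded and continuous on $\Th$ for each $\g$, and fix $\th$ with $t<T$. Suppose that for all $\g\in\R$ and $h\in(0,T-t)$ there is a martingale law $\P$ with
\[
u(\th)\le\E^\P[u^\th(h,B)]\quad\mbox{and}\quad\tfrac12\g\,d\qv_s\le F^\th(s,B,\g)\,ds\ \mbox{ on }[0,h].
\]
Then $-\a-F(\th,\g)\le0$ for all $(\a,\b,\g)\in\underline\cJ_Lu(\th)$ and $L\ge2$.
\end{lem}

\begin{proof}
Let $\tau:=h\we H_\d$. Since $\P[H_\d<h]=O(h^2)$,
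\begin{align*}
0&\le\E^\P[u^\th(\tau,B)]-u(\th)+O(h^2)\\
&\le\E^\P\big[\a\tau+\tfrac12\g\qv_\tau\big]+O(h^2)\le\big(\a+F(\th,\g)\big)h+o(h).\qedhere
\end{align*}
\end{proof}

\subsection{Linear equations: proof of Theorem \ref{thm:lin}}

The volatility on each slot will repeat the average of the signals measured on the slots of the two children. In this subsection, for a large $q\ge2$,
\[
\d_j:=2^{-q(j+1)},\qquad e_j:=2^{-j-3},\qquad\nu_j:=\lceil16\d_j^{-2}e_j^{-2}\rceil.
\]

\noindent{\bf 1.}
Let $K$ be of generation $j$. Divide the middle third of $I_K$ into $\nu_j$ equal intervals. Let $\phi_i$ be the tent function on the $i$-th interval, normalized by $\int\phi_i^2=1$. Define
\[
Y_K(\o):=\frac{\sqrt{\pi/2}}{\nu_j}\sum_i\Big|\int\phi_i'(s)\,\o_s\,ds\Big|,\qquad R_K:=\big[(Y_K-1)/\d_j\big].
\]
For the $\mathbb L^1$ norm, $R_K$ is Lipschitz with constant $C\d_j^{-1}\nu_j^{1/2}\l_j^{-3/2}\le C\d_j^{-2}2^{4j}$.

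Suppose that the volatility on the middle third is the constant $1+\d_jm$, with $|m|\le1$. Then $Y_K$ has the law of $(1+\d_jm)Y$, where $Y\ge0$, $\E Y=1$ and ${\rm Var}\,Y\le1/\nu_j$. So $R_K$ has mean
\[
\psi_j(m):=\E\big([m+Z]\big),\qquad Z:=(m+\d_j^{-1})(Y-1),\qquad\E Z^2\le e_j^2/4.
\]
For $|m|\le1-e_j$ we have $|\psi_j(m)-m|\le e_j/2$ and, almost everywhere,
\[
\psi_j'(m)\ge\E\big(Y1_{\{|Z|<e_j\}}\big)\ge\tfrac34-\E|Y-1|\ge\tfrac12.
\]
Hence $\psi_j$ has a $2$-Lipschitz right inverse $\psi_j^{-1}:[-1+2e_j,1-2e_j]\to[-1,1]$.

\smallskip\noindent{\bf 2.}
Let $g_K$ be the trapezoidal function which equals $1$ on the middle third of $I_K$ and $0$ outside $I_K$. Set
\begin{equation}\label{sigma}
\si(t,\o):=1+\sum_{j\ge0}\ \sum_{K\,{\rm of\,generation}\,j}\d_j\,g_K(t)\,\psi_j^{-1}\Big((1-2e_j)\frac{R_{K'}(\o)+R_{K''}(\o)}2\Big).
\end{equation}
This is non-anticipative, and $|\si-1|\le\frac14$. The $j$-th inner sum is bounded by $\d_j$, and is $d_1$-Lipschitz with constant $C\d_j\d_{j+1}^{-2}2^{4j}$. Its $\a$-H\"older constant is therefore at most
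\[
C\d_j\big(\d_{j+1}^{-2}2^{4j}\big)^\a\le C_q\,2^{-j(q(1-2\a)-4\a)}.
\]
Since $\a<\frac12$, this is summable for large $q$. Thus $\si$ is $\a$-H\"older continuous for $d_1$.

\smallskip\noindent{\bf 3.}
Let $c\in\{0,1\}$ and $n\ge1$. Define $\si_n^c$ by dropping the generations $j>n$ in \eqref{sigma}, and replacing $(R_{K'}+R_{K''})/2$ by $c$ in generation $n$. Then $\si_n^c$ is $d_1$-Lipschitz, and $\si_n^c\to\si$ uniformly. Let $u_n^c(\th)$ be the expectation of $R_{[0,T]}$ for the solution of $dX=\si_n^c\,dW$ started from $\th$. The usual stability estimates for Lipschitz SDEs show that $u_n^c$ is $d_1$-uniformly continuous, see \cite[Section 7]{RTZ}.

Let $\bar R_K(\th)$ be the corresponding expectation of $R_K$, for $K$ of generation $j\le n$. If $I_K$ has not begun at time $t$, Step 1 gives
\[
\bar R_K=(1-2e_j)\frac{\bar R_{K'}+\bar R_{K''}}2\quad\mbox{if }j<n,\qquad\bar R_K=(1-2e_n)c\quad\mbox{if }j=n.
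\]
If $I_K$ has begun and $j<n$, then $\bar R_K$ depends neither on $n$ nor on $c$.

Let $\mathcal S_j(t)$ be the set of blocks of generation $j$ whose slot has begun at time $t$, while the slot of the parent, if any, has not. It has at most two elements. Put $p_j:=\prod_{i<j}(1-2e_i)$, so that $p_j\to p_\infty\ge\frac12$. Iterating from the block $[0,T]$, we find
\[
u_n^c(\th)=\sum_{j<n}2^{-j}p_j\sum_{K\in\mathcal S_j(t)}\bar R_K(\th)+c\,p_{n+1}\big(1-\ell(t)\big)+O(2^{-n}).
\]
Hence $u_n^c$ converges uniformly to a bounded $d_1$-uniformly continuous function $u^c$, and
\[
u^c(T,\cdot)=R_{[0,T]},\qquad u^1-u^0=p_\infty(1-\ell).
\]

\noindent{\bf 4.}
Fix $\th$. The laws of the approximating solutions have a weak limit point $\P^c$, which solves the SDE with coefficient $\si$ started from $\th$. Passing to the limit in the martingale property of $u_n^c$ gives $u^c(\th)=\E^{\P^c}[(u^c)^\th(h,B)]$ for $h\le T-t$. By Lemma \ref{lem:ver}, applied to $\pm u^c$, both $u^0$ and $u^1$ are $\cP_L$-viscosity solutions. For $\th={\bf0}$, the laws $\P^0$ and $\P^1$ give different means to $R_{[0,T]}$, so they are distinct.\qed

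\subsection{The critical exponent: proof of Theorem \ref{thm:half}}

We first describe the idea. In the game behind \eqref{Isaacs}, the maximizer controls the variance where $b>0$, and the minimizer where $b<0$. Each player uses this control to report, at every scale, the gains of a sequence of bets on squared increments. If the reports disagree at scale $j$, the betting moves to that scale. We shall see that a path with such a disagreement, on which one player is truthful, is at distance at least of order $h_j$ from all paths on which the other player is truthful. A $\frac12$-H\"older coefficient can therefore favour the truthful player by an amount of order $\sqrt{h_j}$, and this gives a gain at a rate independent of $j$.

We choose first a small $\e\in(0,\frac14]$, and then a large integer $j_0$. Only generations $j\ge j_0$ are used from now on. Set
\[
e_j:=h_j^{1/50},\quad E_j:=10\sum_{i\ge j}e_i,\quad r_j:=\e h_j,\quad\k:=8\e^2,\quad c_0:=48\sqrt\e.
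\]
We take $j_0$ so large that, in particular, $E_{j_0}\le\k$, $c_0\sqrt{h_{j_0}}\le\frac14$, and $l_j\le2h_j$ and $6\sqrt{h_j}\le e_j$ for $j\ge j_0$. Constants $C$ do not depend on $\e$, $j_0$, or the index $n$ below. The blocks of generation $j$ are numbered $K_{j,m}$, $0\le m<2^j$, from left to right, and the subscript $(j,m)$ stands for $K_{j,m}$.

\subsubsection*{The reports}

Let $I_K=[\tau,\tau+\l_j]$, with first half $I_K^+$ and second half $I_K^-$. On $I_K$ put $\varsigma(t):=\sin(4\pi(t-\tau)/\l_j)$. Define
\[
b:=\pm e_j|\varsigma|\ \mbox{ on }I_K^\pm,\qquad b:=0\ \mbox{ outside these slots}.
\]
Then $b$ is continuous and $|b|\le\frac14$. Let $b_+$ and $b_-$ be its positive and negative parts.

Each of $I_K^\pm$ consists of two quarters of $I_K$. Divide each quarter into $\nu_j:=\lceil h_j^{-1/8}\rceil$ equal intervals. Let $Q_1^\pm$ and $Q_2^\pm$ be $4/\l_j$ times the sum of the squared increments of $\o$ over the intervals of the first and of the second quarter in $I_K^\pm$. The {\it reports} are
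\[
R_K^\pm:=\Big[\frac{\pi}{4e_j}\big(Q_1^\pm\we4-Q_2^\pm\we4\big)\Big],\qquad R^\pm_{j,-1}:=0.
\]
The functions $(Q_i^\pm)^{1/2}$ are Lipschitz for the uniform norm, with constant $4(\nu_j/\l_j)^{1/2}\le Ch_j^{-15/16}$. Since $h_j^{1/16}e_j^{-2}=h_j^{9/400}\to0$, for large $j_0$ we have
\begin{equation}\label{LipR}
|R_K^\pm(\o)-R_K^\pm(\eta)|\le\frac{e_j}{2h_j}\|\o-\eta\|_{t_K}.
\end{equation}
Define the {\it bet} $S_K$ and the {\it disagreement} $x_K$ by
\begin{align*}
S_K&:=\e h_j^{-1/2}\big(|\o_{t_K}-\o_{s_K}|^2-l_j\big),\\
x_{j,m}&:=e_j^{-1}\big(R^+_{j,m-1}-R^-_{j,m-1}-\k mh_j-E_j\big),
\end{align*}
and let $\chi_K:=(0\vee x_K)\we1$. The function $x_K$ depends only on $\o_{s_K\we\cdot}$, and it is $h_j^{-1}$-Lipschitz. Also $x_{j,0}<0$.

A block $K$ of generation $j$ is {\it relevant} for $\o$ if $x_J(\o)<0$ for all blocks $J$ of generation less than $j$ with $s_J\le s_K$. It is {\it active} if, in addition, $x_K(\o)>1$.

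Let $A^\pm$ be the set of $(t,\o)$ which satisfy the following conditions whenever the blocks involved end strictly before $t$:
\begin{itemize}
\item[(A1)] $|R_K^\pm-R_J^\pm|\le e_j$, if $K$ is of generation $j$ and $J$ is a child of $K$;
\item[(A2)] $|R^\pm_{j,m}-R^\pm_{j,m-1}|\le e_j$, if $K_{j,m}$ is relevant;
\item[(A3)] $\pm\big(R^\pm_{j,m'}-R^\pm_{j,m}-\sum_{m<k\le m'}S_{j,k}\big)\le e_j$, if $0\le m<m'$ and $K_{j,k}$ is active for all $m<k\le m'$.
\end{itemize}
Define $A_n^\pm$ in the same way, using only generations at most $n$. A violation is described by finitely many strict inequalities, and it persists under extension. Hence these sets are closed, their complements are stable under extension, and $A_n^\pm$ decreases to $A^\pm$. They all contain ${\bf0}$.

\begin{lem}\label{lem:sep}
Let $(t,\o)\in A^+$ and $(t',\eta)\in A^-$. Let $K$ be a block of generation $j-1\ge j_0$ with $s_K<t\we t'$ and $x_K(\o)\vee x_K(\eta)\ge0$. Then $\|\o-\eta\|_{s_K}>r_j$.
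\end{lem}

\begin{proof}
Suppose that $\|\o-\eta\|_{s_K}\le r_j$. Among the blocks $J$ of generation less than $j$ with $x_J(\o)\vee x_J(\eta)\ge0$, choose one, $K_{i,m}$, with the smallest left endpoint $s$. Then $s\le s_K$ and $m\ge1$. Let $k_1:=m2^{j-i}-1$. The blocks $K_{j,k}$, $k\le k_1$, end before $s$. By minimality of $s$, they are relevant for both paths. Put
\[
\Delta_{j,k}:=R^+_{j,k}(\o)-R^-_{j,k}(\eta)-\k(k+1)h_j,
\]
and define $\Delta_{i,m-1}$ in the same way. By \eqref{LipR}, for either of the two paths,
\begin{equation}\label{xD}
|e_jx_{j,k}+E_j-\Delta_{j,k-1}|\le e_j\quad(0\le k\le k_1),\qquad|e_ix_{i,m}+E_i-\Delta_{i,m-1}|\le e_i.
\end{equation}
Let $k_0$ be the largest $k\le k_1$ with $x_{j,k}(\o)\we x_{j,k}(\eta)\le1$. It exists because $x_{j,0}<0$. By \eqref{xD} and (A2),
\[
\Delta_{j,k_0}\le\Delta_{j,k_0-1}+2e_j\le E_j+4e_j.
\]

The $\nu:=k_1-k_0$ blocks $K_{j,k}$, $k_0<k\le k_1$, are active for both paths. Write $h:=h_j$, and let $q(\o)$ and $q(\eta)$ be the sums of the squared increments over these blocks. Since $|R^-|\le1$, condition (A3) for $\eta$ gives $\sum S_{j,k}(\eta)\le3$. Hence $q(\eta)\le2\nu h+3\sqrt h/\e$. Moreover, $\sqrt{q(\o)}\le\sqrt{q(\eta)}+2\e h\sqrt\nu$. Therefore
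\[
q(\o)-q(\eta)\le2\e\sqrt h\,\big(\nu h+q(\eta)\big)+4\e^2h^2\nu\le8\e\sqrt h\,\nu h+6h.
\]
It follows that $\sum\big(S_{j,k}(\o)-S_{j,k}(\eta)\big)\le\k\nu h+e_j$. Condition (A3) for both paths now yields
\[
\Delta_{j,k_1}\le\Delta_{j,k_0}+3e_j\le E_j+7e_j.
\]

Finally, $K_{j,k_1}\subset K_{i,m-1}$ and $(k_1+1)h_j=mh_i$. By (A1) and \eqref{xD}, for either path,
\[
e_ix_{i,m}+E_i\le E_j+7e_j+e_i+2\sum_{l=i}^{j-1}e_l<E_j+10\sum_{l=i}^{j-1}e_l=E_i.
\]
So $x_{i,m}<0$ for both paths, which contradicts the choice of $K_{i,m}$.
\end{proof}

\subsubsection*{The coefficient}

With $j$ denoting the generation of $K$, define
\[
f(t,\o):=\sup_K\ \min\big\{r_{j+1}\chi_K(\o),\ \dist(t,\R\setminus K)\big\},\qquad D^\pm:=\dist(\cdot,A^\pm).
\]
The function $f$ is non-anticipative and $1$-Lipschitz for $d_\infty$. It is also $1$-Lipschitz in $t$ along each path.

We claim that $f\le D^\mp$ on $A^\pm$. Let $\th\in A^\pm$ and $\th'\in A^\mp$, and let $K$ give a positive term in $f(\th)$. If $t'\le s_K$, then $d_\infty(\th,\th')\ge t-s_K$. Otherwise $d_\infty(\th,\th')>r_{j+1}$ by Lemma \ref{lem:sep}. In both cases the term is at most $d_\infty(\th,\th')$, as claimed. Now set
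\[
a:=1+c_0\big(\sqrt{f\we D^-}-\sqrt{f\we D^+}\big),\qquad a^\pm:=1\pm c_0\sqrt f.
\]
Then $|a-1|\le\frac14$ and $|a(\th)-a(\th')|\le2c_0(d_\infty(\th,\th')\we1)^{1/2}$, where $c_0$ is as small as we wish. By the claim,
\begin{equation}\label{aa}
a=a^\pm\quad\mbox{on }A^\pm.
\end{equation}

\subsubsection*{A truthful strategy}

Fix $n\ge j_0$. For blocks of generation $j\in[j_0,n]$, put
\[
\pi_K:=\chi_K\prod_{J\supsetneq K}(1-\chi_J),\qquad M_K:=\e h_j^{-1/2}\Big(|\o_{t_K}-\o_{s_K}|^2-\int_Ka^+(s,\o)\,ds\Big).
\]
The weight $\pi_K$ depends only on $\o_{s_K\we\cdot}$, and the weights of nested blocks sum to at most $1$. The maximizer's gains are
\[
U(t):=3\k\,\ell(t)+\sum_{K:\,t_K\le t}\pi_KM_K.
\]
Let $\b_n(t,\o):=e_j[U(s_K)]\varsigma(t)$ for $t\in I_K^+$ and $j_0\le j\le n$, and $\b_n:=0$ elsewhere. This function is continuous on $\Th$, and $|\b_n|\le b_+$. Let $\cM_n(\th)$ be the set of martingale laws such that
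\[
\Big|\frac{d\qv_s}{ds}-(a^++\b_n)^\th(s,B)\Big|\le b_-(t+s)\quad\mbox{for a.e. }s\le T-t.
\]
Let $K_*:=K_{j_0,\,2^{j_0}-2}$ and $\Xi^\pm:=R^\pm_{K_*}\mp\k$. Define the continuous payoff
\[
\xi_n(\o):=(-2)\vee\Big(\Xi^+(\o)-n\dist\big(\o,\{\o':(T,\o')\in A_n^+\}\big)\Big).
\]

\begin{lem}\label{lem:win}
If $\e$ is small enough and $j_0$ is then large enough, we have $\E^\P[\xi_n]\ge\k$ for all $n\ge j_0$ and $\P\in\cM_n({\bf0})$.
\end{lem}

\begin{proof}
{\bf 1.} We begin with moment bounds; $\|\cdot\|_p$ denotes the norm of $\mathbb L^p(\P)$, $p\ge2$. The density of $\qv$ differs from $a^+$ only on slots, and by at most $1$. By It\^o's formula, for $J$ of generation $i$,
\[
M_J=2\e h_i^{-1/2}\int_J(B_s-B_{s_J})\,dB_s+O(h_i^{5/4}).
\]
The blocks ending in $(s_K,t_K]$ are exactly the blocks $J\subset K$. Summing over them, for $K$ of generation $j$,
\begin{equation}\label{dU}
U(t_K)-U(s_K)=3\k h_j+\int_KZ^K_s\,dB_s+O(h_j^{5/4}),
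\end{equation}
where
\[
Z_s^K:=2\e\sum_{J:\,s\in J\subset K}\pi_J\,h_{i(J)}^{-1/2}(B_s-B_{s_J})
\]
and $i(J)$ is the generation of $J$. Jensen's inequality, followed by conditioning at $s_J$, gives
\[
\E^\P|Z_s^K|^p\le C_p\e^p\sum_{J\ni s}\E^\P[\pi_J]\le C_p\e^p\quad\mbox{for a.e. }s.
\]
By the Burkholder inequality, $\|U(t_K)-U(s_K)\|_p\le C_p\sqrt{h_j}$.

On $I_K^+$ the density of $\qv$ is exactly $a^++e_j[U(s_K)]\varsigma$. There $a^+$ oscillates by at most $C\sqrt{\l_j}$, and $\varsigma$ has averages $\pm2/\pi$ on the two quarters. Each $Q_i^+$ differs from the average density on its quarter by a sum of $\nu_j$ martingale differences, of total $\mathbb L^p$ norm at most $C_p\nu_j^{-1/2}$. Hence
\[
\big\|R_K^+-[U(s_K)]\big\|_p\le C_p\,e_j^{-1}h_j^{1/16}.
\]
Finally, summing \eqref{dU} over generation $j_0$ shows that
\begin{equation}\label{top}
U(s_{j_0,m})=3\k mh_{j_0}+\mathcal N_m+O(h_{j_0}^{1/4}),
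\end{equation}
where $\mathcal N$ is a centered martingale with $\|\max_m|\mathcal N_m|\|_4\le C\e$.

\smallskip\noindent{\bf 2.} Let $\mathcal G$ be the event on which $|U(s_{j_0,m})|\le\frac12$ for all $m$, and
\[
|U(t_K)-U(s_K)|\le e_j/8,\qquad\big|R_K^+-[U(s_K)]\big|\le e_j/8
\]
for all blocks of generation $j\in[j_0,n]$. Step 1 with $p=100$ and a union bound give $\P[\mathcal G^c]\le C\e^4+Ch_{j_0}$. We show that $(T,B)\in A_n^+$ on $\mathcal G$.

If $J$ is a child of $K$, then $s_J$ equals $s_K$ or $t_{K'}$, so $|U(s_J)-U(s_K)|\le e_j/8$. Consequently $|U(s_K)|\le1$ for all blocks, and $R_K^+$ is within $e_j/4$ of both $U(s_K)$ and $U(t_K)$. This gives (A1).

Suppose that $K_{j,m}$ is relevant. If $m=0$, then $U(s_{j,0})=0$. If $m\ge1$, the blocks ending in $(t_{j,m-1},s_{j,m}]$ have generation less than $j$, hence weight zero, and $\ell$ is constant on this interval. Thus $U(s_{j,m})=U(t_{j,m-1})$. This gives (A2).

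Suppose that $K$ is active. Then $\pi_K=1$, and its proper sub-blocks have weight zero. Also $f\ge r_{j+1}$ on $K$, except on a set of length $2r_{j+1}$. Therefore
\[
S_K-M_K=\e c_0h_j^{-1/2}\int_K\sqrt f\,ds\ge\e c_0\sqrt{\e/2}\,(1-\e)h_j\ge3\k h_j.
\]
Hence $U(t_K)-U(s_K)=3\k h_j+M_K\le S_K$. Summing over consecutive active blocks gives (A3).

\smallskip\noindent{\bf 3.} On $\mathcal G$ we thus have $\xi_n=\Xi^+\ge U(s_{K_*})-e_{j_0}-\k$, and always $\xi_n\ge-2$. By \eqref{top} and the Cauchy-Schwarz inequality,
\[
\E^\P[\xi_n]\ge2\k-C\e^3-o(1),
\]
where $o(1)\to0$ as $j_0\to\infty$, uniformly in $n$ and $\P$. Since $\k=8\e^2$, the lemma follows.
\end{proof}

\subsubsection*{The semisolutions}

Define
\[
w_n(\th):=\min_{\P\in\cM_n(\th)}\E^\P[\xi_n(\o\otimes_tB)],\qquad u(\th):=\limsup_{n\to\infty,\ \th'\to\th}w_n(\th').
\]
Then $u$ is u.s.c., $|u|\le2$, and $u({\bf0})\ge\k$ by Lemma \ref{lem:win}. Since $\Xi^+$ is continuous and is determined before time $T$, we have $u(T,\cdot)\le\Xi^+$.

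If $\th\notin A^+$, some neighbourhood of $\th$ is disjoint from some $A^+_{n_0}$. For large $n$, $\xi_n$ then equals $-2$ on all paths extending points close to $\th$. So $u=-2$ on the complement of $A^+$. This complement is stable under extension, and Lemma \ref{lem:ver} gives the subsolution inequality there.

Now let $\th\in A^+$ with $t<T$. The sets $\cM_n(\cdot)$ are nonempty, lie in a fixed compact set, and have a closed graph. Hence $w_n$ is l.s.c., and there is a Borel selection of minimizers \cite[Proposition 7.33]{BS}. Pasting this selection at time $h$ shows that
\begin{equation}\label{DPP}
w_n(\th')\le\E^\P[w_n^{\th'}(h,B)]\quad\mbox{for all }\P\in\cM_n(\th')\mbox{ and }h\le T-t'.
\end{equation}
Fix $\g\in\R$ and $h<T-t$. Take $\th_k\to\th$ and $n_k\to\infty$ with $w_{n_k}(\th_k)\to u(\th)$. Let $\P_k\in\cM_{n_k}(\th_k)$ be a law with variance $a^++\b_{n_k}-{\rm sgn}(\g)\,b_-$, and let $\P$ be a weak limit point. By \eqref{DPP}, Skorokhod's representation and Fatou's lemma, $u(\th)\le\E^\P[u^\th(h,B)]$.

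Under $\P$ the variance is within $b_+$ of $a^+-{\rm sgn}(\g)\,b_-$. Its product with $\g$ is therefore at most $a^+\g+b|\g|$. Lemma \ref{lem:ver} and \eqref{aa} give the subsolution inequality for \eqref{Isaacs} at $\th$. Thus $u$ is a $\cP_L$-viscosity subsolution.

The supersolution is obtained by exchanging the players. Replace $a^+,I_K^+,R^+,A^+$ by $a^-,I_K^-,R^-,A^-$, exchange $b_+$ and $b_-$, and replace $3\k\ell$ by $-3\k\ell$ in $U$. On active blocks we now have $M_K-S_K\ge3\k h_j$. Hence $U(t_K)-U(s_K)\ge S_K$, as (A3) requires. The moment bounds are unchanged. We use the payoff $2\we(\Xi^-+n\dist(\cdot,\{\o':(T,\o')\in A_n^-\}))$, maximize over laws, and take the lower limit. This gives a $\cP_L$-viscosity supersolution $v$ with
\[
|v|\le2,\qquad v({\bf0})\le-\k,\qquad v(T,\cdot)\ge\Xi^-,\qquad v=2\ \mbox{ outside }A^-.
\]

It remains to compare the terminal values. If $(T,\o)\notin A^+\cap A^-$, then $u(T,\o)=-2$ or $v(T,\o)=2$. If $(T,\o)\in A^+\cap A^-$, Lemma \ref{lem:sep} with $\eta=\o$ shows that $x_K(\o)<0$ for all blocks. For the block following $K_*$, this gives
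\[
R^+_{K_*}-R^-_{K_*}\le\k+E_{j_0}\le2\k,
\]
that is, $\Xi^+\le\Xi^-$. In all cases $u(T,\o)\le v(T,\o)$, whereas $u({\bf0})-v({\bf0})\ge2\k>0$.\qed

\medskip\noindent{\bf Proof of Corollary \ref{cor:iff}.}
Sufficiency is Theorem \ref{thm:ell}. If \eqref{crit} fails, then by monotonicity $\rho(r)\ge c(r\we1)^{1/2}$ for some $c>0$ and all $r>0$. With this $c$, equation \eqref{Isaacs} satisfies Assumptions \ref{A0} and \ref{AU} with modulus $\rho$. Comparison fails for it, by Theorem \ref{thm:half} and Lemma \ref{lem:PL}. For $d>1$, let $a$, $u$ and $v$ depend on the first coordinate only, and add one half of the Laplacian in the other coordinates. The proof of Lemma \ref{lem:ver} applies, for $L$ large, after adjoining independent Brownian coordinates.\qed

\begin{thebibliography}{99}
\bibitem{BS} D.~Bertsekas and S.~Shreve, {\it Stochastic Optimal Control: The Discrete Time Case}, Academic Press, 1978.
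\bibitem{BP} J.~Borwein and D.~Preiss, A smooth variational principle with applications to subdifferentiability and to differentiability of convex functions, {\it Trans. Amer. Math. Soc.} 303 (1987).
\bibitem{CF} R.~Cont and D.-A.~Fourni\'e, Functional It\^o calculus and stochastic integral representation of martingales, {\it Ann. Probab.} 41 (2013).
\bibitem{CGRR} A.~Cosso, F.~Gozzi, M.~Rosestolato and F.~Russo, Path-dependent Hamilton-Jacobi-Bellman equation: uniqueness of Crandall-Lions viscosity solutions, arXiv:2107.05959.
\bibitem{CIL} M.~Crandall, H.~Ishii and P.-L.~Lions, User's guide to viscosity solutions of second order partial differential equations, {\it Bull. Amer. Math. Soc.} 27 (1992).
\bibitem{DS} S.~Daudin and B.~Seeger, A comparison principle for semilinear Hamilton-Jacobi-Bellman equations in the Wasserstein space, {\it Calc. Var. Partial Differential Equations} 63 (2024).
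\bibitem{Dupire} B.~Dupire, Functional It\^o calculus, {\it Quant. Finance} 19 (2019).
\bibitem{EKTZ} I.~Ekren, C.~Keller, N.~Touzi and J.~Zhang, On viscosity solutions of path dependent PDEs, {\it Ann. Probab.} 42 (2014).
\bibitem{ETZ} I.~Ekren, N.~Touzi and J.~Zhang, Viscosity solutions of fully nonlinear parabolic path dependent PDEs, Parts I and II, {\it Ann. Probab.} 44 (2016).
\bibitem{FK} U.~Feige and J.~Kilian, Making games short, {\it Proc. 29th ACM Symposium on Theory of Computing} (1997).
\bibitem{Gom} M.~Gomoyunov, Path-dependent Hamilton-Jacobi equations: uniqueness results for viscosity solutions defined via families of compact sets, arXiv:2604.25305.
\bibitem{IL} H.~Ishii and P.-L.~Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, {\it J. Differential Equations} 83 (1990).
\bibitem{Kob} M.~Kobylanski, Backward stochastic differential equations and partial differential equations with quadratic growth, {\it Ann. Probab.} 28 (2000).
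\bibitem{KS} A.~Kulik and M.~Scheutzow, Well-posedness, stability and sensitivities for stochastic delay equations: a generalized coupling approach, {\it Ann. Probab.} 48 (2020); arXiv:1808.06050.
\bibitem{Luk} N.~Lukoyanov, On viscosity solution of functional Hamilton-Jacobi type equations for hereditary systems, {\it Proc. Steklov Inst. Math.} 259 (2007).
\bibitem{RR} Z.~Ren and M.~Rosestolato, Viscosity solutions of path-dependent PDEs with randomized time, {\it SIAM J. Math. Anal.} 52 (2020); arXiv:1806.07654.
\bibitem{RTZ} Z.~Ren, N.~Touzi and J.~Zhang, Comparison of viscosity solutions of fully nonlinear degenerate parabolic path-dependent PDEs, {\it SIAM J. Math. Anal.} 49 (2017); arXiv:1511.05910.
\bibitem{SV} D.~Stroock and S.~R.~S.~Varadhan, {\it Multidimensional Diffusion Processes}, Springer, 1979.
\bibitem{TZ} S.~Tang and J.~Zhou, Viscosity solutions of second order path-dependent partial differential equations and applications, arXiv:2405.06309.
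\bibitem{Tsi} B.~Tsirelson, An example of a stochastic differential equation having no strong solution, {\it Theory Probab. Appl.} 20 (1975).
\bibitem{Zhou} J.~Zhou, Viscosity solutions to second order path-dependent Hamilton-Jacobi-Bellman equations and applications, {\it Ann. Appl. Probab.} 33 (2023); arXiv:2005.05309.
\bibitem{ZTZ} J.~Zhou, N.~Touzi and J.~Zhang, Viscosity solutions for HJB equations on the process space, arXiv:2401.04920.
\end{thebibliography}

\end{document}
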